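\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\jm}[1]{{\mathrm j}\,(#1)}
\newcommand{\length}{{\rm length}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{1ex}}

\begin{document}

\title{\Large Bounding {\L}ojasiewicz exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gwo\'zdziewicz and Koll\'ar bounded the {\L}ojasiewicz exponents of real
polynomials at an isolated zero in terms of the degree $d$ and the number
$n$ of variables. We prove that both bounds hold for arbitrary zero sets,
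and that Koll\'ar's bound holds for every semialgebraic function described
by polynomials of degree $d$. For fixed $n$, the worst exponent therefore
has order exactly $d^n$. The proof passes to a one-dimensional ring by
generic elements and saturation, as in the length formula for the
j-multiplicity.
\end{abstract}

\section{Introduction}
Let $d \geq 2$ and let $f$ be a real polynomial of degree at most $d$ in
$n$ variables with $f(0) = 0$. By the work of {\L}ojasiewicz \cite{l},
there are constants $N \geq 1$ and $\gamma > 0$ such that
\begin{equation}\label{eq:loj}
|\nabla f(x)| \geq \gamma\,|f(x)|^{1-1/N}
\hspace{2ex}\mbox{and}\hspace{2ex}
|f(x)| \geq \gamma\,\dist(x, f^{-1}(0))^N
\end{equation}
near the origin. If the origin is an isolated real zero of $f$, then
$N = (d-1)^n + 1$ works, by a theorem of Gwo\'zdziewicz \cite{g}.
Koll\'ar \cite{k} treated systems. If the maximum $\Phi$ of any number of
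polynomials of degree at most $d$ vanishes at the origin and is positive
on a punctured neighborhood, then $\Phi(x) \geq \gamma\,|x|^N$ near the
origin with
\[
N = \binom{n-1}{\lfloor (n-1)/2 \rfloor}\, d^n\,.
\]
The inequalities (\ref{eq:loj}) extend to semialgebraic functions, with
subgradients in place of the gradient. In that form the exponent governs
the rate of convergence of descent methods (see \cite{bdl}, \cite{bdlm}).

The problem considered here is whether these two bounds remain valid when
the zero set is arbitrary. The general bounds known to us are all larger.
After the first singly exponential estimate of Solern\'o \cite{s},
D'Acunto and Kurdyka \cite{dk} obtained $d(3d-3)^{n-1}$ for one polynomial
(see also \cite{p}), and Kurdyka and Spodzieja \cite{ks} obtained
$d(6d-3)^{n-1}$ for systems of equations. For systems of inequalities,
the power of $d$ in the bounds of \cite{lmp} and \cite{kss} grows with the
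number of inequalities. Basu and Mohammad-Nezhad \cite{bm} removed this
dependence. They proved the bound $(8d)^{2(n+7)}$ for the inequality
$|f| \geq \gamma\,|g|^N$ between two semialgebraic functions, and deduced
the bound $d^{O(n^2)}$ for the distance to the solution set of a system.
For the gradient inequality of a Nash function of degree $d$, the bound
of \cite{oss} is $2(2d-1)^{3n+1}$.

We answer the question affirmatively. First, (\ref{eq:loj}) holds with
\[
N = (d-1)^n + 1
\]
for every $f$. Next, we set
\[
\kappa(n,d) = \max_{1 \leq k \leq n}\,
\binom{n-1}{k-1}\, d^k (d-1)^{n-k}\,.
\]
This number does not exceed Koll\'ar's bound or $d(2d-1)^{n-1}$.
Let $\Phi : \rr^n \rightarrow \rr \cup \{+\infty\}$ be a function whose
graph or epigraph is a Boolean combination of any number of polynomial
inequalities of degree at most $d$. We prove that, for $x$ in a compact
set and $\Phi(x)$ close to a given value $y_0$, every subgradient $\xi$ of
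$\Phi$ at $x$ satisfies
\[
|\xi| \geq \gamma\,|\Phi(x) - y_0|^{1 - 1/\kappa(n,d)}\,.
\]
It follows that Koll\'ar's bound holds for the distance to the solution
set of an arbitrary polynomial system, and that $(8d)^{2(n+7)}$ can be
replaced by $\kappa(n+1,d)$. No exponents smaller than $d^n$ and
$d^{n+1}$, respectively, are possible. Thus the order of growth in $d$ is
determined for all $n$, and $\kappa(n,d)$ is the exact answer for
$n \leq 2$ and for $(n,d) = (3,2)$. We do not determine the exact value in
the remaining cases.

The method comes from the length formula for the j-multiplicity, due to
Achilles and Manaresi \cite{am}, in the form given by Nishida and Ulrich
\cite[3.6]{nu}. For an ideal $I$ of a Noetherian local ring $R$ of
dimension $c > 0$ with infinite residue field, and general elements
$a_1, \dots, a_c$ of $I$, it reads
\begin{equation}\label{eq:length}
\jm{I} = \length R\,/\,\bigl(((a_1, \dots, a_{c-1}) : I^\infty)
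+ a_cR\bigr)\,.
\end{equation}
Saturation discards the excess part of the intersection, and what remains
is a curve, however large the zero set of $I$ may be. We apply this
construction to the ideal generated by the coordinates of the subgradient.
The exponent is then bounded by a length on the curve, and the length by a
B\'ezout number. Since the curve is complex, the Euclidean norm never
enters its equations, and this keeps the degrees small.

Some other ingredients are also known. The description of {\L}ojasiewicz
exponents by Rees valuations is due to Lejeune-Jalabert and Teissier
\cite{ljt}, and for an isolated complex critical point our curve is a form
of the polar curve used in \cite{t}. Ein and Lazarsfeld \cite{el} bounded
Rees valuations by B\'ezout numbers, and the estimate of $v(I)$ in the
proof of \ref{2.6} is a case of theirs. That limits of conormal varieties
are conormal is classical (see \cite{kl}), and the numbers defining
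$\kappa(n,d)$ are of the type computed in \cite{k} and \cite{nr}.

In Section 2 we construct the curve, prove a gradient inequality on complex
Legendrian varieties, and bound the degrees of certain limits of such
varieties. In Section 3 we show that all subgradients of a semialgebraic
function lie on these limits. The main results are \ref{3.3} and
\ref{3.5}. Section 4 contains a computation with (\ref{eq:length}) and the
examples that give the lower bounds.

\section{Complex case}
Let $A$ be a finitely generated $\cc$-algebra which is a domain of
dimension $m > 0$, and let $K$ be its field of fractions. A valuation $v$
of $K$ with value group $\mathbb{Z}$ is {\it divisorial} if its ring $V$ is
the localization of a normal finitely generated $\cc$-algebra at a prime
of height one. Its residue field $k(v)$ then has transcendence degree
$m - 1$. Modules of differentials are taken over $\cc$.

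Let $I = (\xi_1, \dots, \xi_n)$ be a nonzero proper ideal of $A$. The
{\it Rees valuations} of $I$ are the divisorial valuations obtained by
localizing the normalizations of the rings $A[I/\xi_l]$, $\xi_l \neq 0$, at
the minimal primes of $\xi_l$. There are finitely many of them. We use
three standard facts.
\begin{itemize}
\item[(R)]
Let $\gm$ be a maximal ideal of $A$. An element $h \in A$ is integral over
$I^NA_\gm$ if and only if $v(h) \geq N v(I)$ for all Rees valuations $v$ of
$I$ whose center is contained in $\gm$ (\cite[Chapter 10]{hs}).
\item[(D)]
Let $K$ be a function field in one variable over a field $F$, and let
$g \in K$ be transcendental over $F$. Then
$\sum w(g)\,[k(w) : F] = [K : F(g)]$, the sum being over the places $w$ of
$K/F$ with $w(g) > 0$ (\cite[1.4.11]{st}).
\item[(B)]
Consider $a + b$ equations on $\cc^a \times \pp^b$ of bidegrees
$(d_i, e_i)$. This means that the $i$-th one has degree at most $d_i$ on
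$\cc^a$ and is homogeneous of degree $e_i$ on $\pp^b$. The number of
isolated solutions is at most the coefficient of $\alpha^a\beta^b$ in
$\prod_i (d_i\alpha + e_i\beta)$ (\cite{ms}).
\end{itemize}

\begin{lem}\label{2.1}
Let $v$ be a divisorial valuation with ring $V$ and uniformizer $\pi$. Let
$0 \neq g \in V$ and $b = v(g) > 0$. Then $dg = \pi^{b-1}\eta$, where $\eta$
is part of a basis of the free module $\Omega_V$ and has image zero in
$\Omega_{k(v)}$.
\end{lem}
\pf
The ring $V$ is a local ring of a smooth complex variety. So $\Omega_V$ is
free and the sequence
\[
0 \longrightarrow \pi V/\pi^2 V \longrightarrow \Omega_V \otimes k(v)
\longrightarrow \Omega_{k(v)} \longrightarrow 0
\]
is exact. Write $g = u\pi^b$ with $u$ a unit, and take
$\eta = bu\,d\pi + \pi\,du$. Modulo $\pi\Omega_V$ this is a nonzero multiple
of $d\pi$, which gives both properties.

\vspace{1em}
The ring $C$ in the next lemma is the analogue, with generic coefficients,
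of the one-dimensional ring behind (\ref{eq:length}).

\begin{lem}\label{2.2}
Let $v$ be a Rees valuation of $I$ with ring $V$ and center
$\gp \subset A$, and put $c = {\rm ht}\,\gp$. Let $x_1, \dots, x_s \in A$
generate $A/\gp$ as a $\cc$-algebra. After renumbering the $x_j$ and,
separately, the $\xi_i$, we have $v(\xi_c) = v(I)$, and the following hold
for
\[
u_i = \xi_i/\xi_c\,, \hspace{3ex}
F = \cc(x_1, \dots, x_{m-c}, u_1, \dots, u_{c-1})\,.
\]
\begin{itemize}
\item[{\rm (i)}]
$v$ is trivial on $F$, and $K$ has transcendence degree one over $F$.
\item[{\rm (ii)}]
Put $A' = A \otimes_{\cc[x_1, \dots, x_{m-c}]} F$ and
$a_i = \xi_i \otimes 1 - \xi_c \otimes u_i$. Then
\[
C = A'\,/\,((a_1, \dots, a_{c-1}) :_{A'} \xi_c^{\,\infty})
\]
is a one-dimensional subring of $V$ with field of fractions $K$.
\item[{\rm (iii)}]
Every nonzero $g \in \gp$ is transcendental over $F$, and
\[
v(g) \leq \length C/gC \leq [K : F(g)]\,.
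\]
\end{itemize}
\end{lem}
\pf
Choose $l$ such that $V$ is a localization of the normalization of
$A[I/\xi_l]$. Then $v(\xi_l) = v(I)$. Since normalization is finite, $k(v)$
is algebraic over the field generated by the residues of the $x_j$ and the
$\xi_i/\xi_l$. We choose $m - c$ of the $x_j$ giving a transcendence basis
of $A/\gp$, and complete them by $c - 1$ of the quotients to a
transcendence basis of $k(v)$. After renumbering, $l = c$ and the chosen
elements are the listed generators of $F$. A nonzero polynomial in them has
nonzero residue, and (i) follows.

The ring $A'$ is a localization of a polynomial ring
$A[U_1, \dots, U_{c-1}]$, with $U_i$ corresponding to $1 \otimes u_i$.
Inverting $\xi_c$ and factoring out the $a_i$ eliminates the $U_i$ and
leaves a localization of $A_{\xi_c}$ inside $K$. Hence the saturation in
(ii) is the kernel of the multiplication map $A' \rightarrow K$. So $C$ is
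the $F$-subalgebra of $K$ generated by $A$, and (ii) follows from (i).

As $v$ is trivial on $F$, it is trivial on the elements algebraic over
$F$. Thus $g$ is transcendental over $F$. For a maximal ideal $\gq$ of $C$,
the length of $C_\gq/gC_\gq$ equals $\sum w(g)\,[k(w) : C/\gq]$, where $w$
runs over the places of $K/F$ centered at $\gq$
(\cite[Example 1.2.3]{f}). We add these equalities over all $\gq$
containing $g$. One of the places that occur is $v$, which gives the first
inequality. The second follows from (D).

\vspace{1em}
The following also results from the formula for the j-multiplicity in
\cite{kv}.

\begin{lem}\label{2.3}
In the situation of \ref{2.2} we have $v(I) \leq \jm{IA_\gp}$.
\end{lem}
\pf
Let $G$ be the associated graded ring of $IA_\gp$. By definition,
$\jm{IA_\gp}$ is the multiplicity in dimension $c$ of the $G$-module
$H = {\mathrm H}^0_{\gp}(G)$. Let $O$ be the localization of $A[I/\xi_c]$ at
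the center of $v$. It has dimension one, and its residue field has
transcendence degree $c - 1$ over $A/\gp$. So it corresponds to a minimal
prime $\gP$ of $G$ with $\gp G \subseteq \gP$ and $\dim G/\gP = c$. Since
$G_\gP$ is Artinian, $H_\gP = G_\gP$. The associativity formula now gives
\[
\jm{IA_\gp} \geq \length G_\gP = \length O/\xi_cO \geq v(\xi_c)\,.
\]

\vspace{1em}
From here on, $x_1, \dots, x_n, y, \xi_1, \dots, \xi_n$ are the coordinates
of $\cc^{2n+1}$. Let $\Lambda \subset \cc^{2n+1}$ be an irreducible closed
subvariety of dimension $n$, with coordinate ring $A$ and function field
$K$, and let $I = (\xi_1, \dots, \xi_n)A$. The variety $\Lambda$ is
{\it Legendrian} if
\[
dy = \xi_1\,dx_1 + \cdots + \xi_n\,dx_n \hspace{2ex}\mbox{in $\Omega_K$}\,.
\]
The basic example is the set of points $(x, f(x), \nabla f(x))$ for a
polynomial $f$.

We call a sequence $\phi = (\phi_1, \dots, \phi_{n-1})$ in $K$
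{\it admissible} if $\phi, y$ is a transcendence basis of $K$ and, for some
$l$ with $\xi_l \neq 0$ in $K$, every $\phi_i$ is one of the $x_j$ or one of
the $\xi_j/\xi_l$. Let $\delta(\Lambda)$ be the largest degree
$[K : \cc(\phi, y)]$ for $\phi$ admissible, and let $\delta(\Lambda) = 0$ if
there is no such sequence.

\begin{lem}\label{2.4}
Let $\Lambda$ be Legendrian with $y$ not constant and $I \neq A$. Let $v$ be
a Rees valuation of $I$. Then there exists $y_0 \in \cc$ such that
\[
v(I) < v(y - y_0) \leq \delta(\Lambda)\,.
\]
\end{lem}
\pf
Note that $I \neq 0$ because $dy \neq 0$. The defining relation holds in
$\Omega_V \subset \Omega_K$, so $dy \in I\Omega_V$. In particular the residue
of $y$ has differential zero in $\Omega_{k(v)}$, and hence is a constant
$y_0$. Put $b = v(y - y_0)$. By \ref{2.1}, $dy \not\in \pi^b\Omega_V$.
Therefore $v(I) < b$.

The center $\gp$ of $v$ contains $y - y_0$ and all $\xi_i$, so $A/\gp$ is
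generated by the $x_j$. We apply \ref{2.2} with $g = y - y_0$. The
generators of $F$ form an admissible sequence, and
$b \leq [K : F(y)] \leq \delta(\Lambda)$.

\begin{thm}\label{2.5}
Let $\Lambda$ be Legendrian, let $p \in \Lambda$ have maximal ideal $\gm$,
and let $N \geq 2$ be an integer. Assume one of the following.
\begin{itemize}
\item[{\rm (a)}]
$N \geq \delta(\Lambda)$.
\item[{\rm (b)}]
$N > v(I)$ for all Rees valuations $v$ of $I$ with center contained in
$\gm$.
\end{itemize}
Then there is $\gamma > 0$ such that
$|\xi| \geq \gamma\,|y - y(p)|^{1-1/N}$ on a neighborhood of $p$ in
$\Lambda$, for the usual topology.
\end{thm}
\pf
We may assume that $y$ is not constant and that $\xi(p) = 0$. Let $v$ be a
Rees valuation with center contained in $\gm$. The constant $y_0$ of
\ref{2.4} must be $y(p)$. Put $a = v(I)$ and $b = v(y - y_0)$, so that
$a + 1 \leq b \leq \delta(\Lambda)$. In case (a) we use $a/b \leq 1 - 1/b$,
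and in case (b) we use $a/b \leq 1 - 1/(a+1)$. Either way
$a/b \leq 1 - 1/N$.

By (R), the element $h = (y - y_0)^{N-1}$ satisfies an equation
\[
h^r + c_1h^{r-1} + \cdots + c_r = 0
\hspace{2ex}\mbox{with $c_i \in I^{Ni}A_\gm$}\,.
\]
Near $p$ we have $c_i = O(|\xi|^{Ni})$. Since
$|h| \leq 2\max_i |c_i|^{1/i}$, we get $h = O(|\xi|^N)$, as required.

\begin{cor}\label{2.6}
Let $f \in \cc[x_1, \dots, x_n]$ be nonconstant of degree at most $d$, where
$d \geq 2$, and let $I$ be the ideal of its partial derivatives. Let $p$ be
a critical point of $f$. Then
\[
|\nabla f(x)| \geq \gamma\,|f(x) - f(p)|^{1-1/N}
\]
near $p$, for some $\gamma > 0$, if $N$ is either of the following numbers.
\begin{itemize}
\item[{\rm (i)}]
$1 + \max_\gp \jm{I_\gp}$, where $\gp$ runs over the centers of the Rees
valuations of $I$ that pass through $p$.
\item[{\rm (ii)}]
$(d-1)^n + 1$.
\end{itemize}
\end{cor}
\pf
We apply \ref{2.5}\,(b) with $A = \cc[x_1, \dots, x_n]$, $y = f$ and
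$\xi = \nabla f$. Then (i) follows from \ref{2.3}. For (ii) we take
$g = \xi_c$ in \ref{2.2} and obtain
\[
v(I) \leq [K : F(\xi_c)]
= [K : \cc(x_1, \dots, x_{n-c}, \xi_1, \dots, \xi_c)]\,.
\]
This degree is the number of points in a general fiber of a dominant
polynomial map $\cc^n \rightarrow \cc^n$. By (B) it is at most $(d-1)^c$.

\vspace{1em}
We now construct the Legendrian varieties needed for nonsmooth functions.
Write $z = (x, y) \in \cc^{n+1}$. Let $Q = (Q_1, \dots, Q_k)$, $k \geq 1$, be
polynomials in $z$ of degree at most $d$, where $d \geq 2$. Let $U(Q)$ be
the set of points $(z, \xi, t) \in \cc^{2n+2}$ such that
$Q_1(z) = \cdots = Q_k(z) = t$, the vectors $\nabla Q_i(z)$ are linearly
independent, and
\begin{equation}\label{eq:mult}
(\xi, -1) = \lambda_1\nabla Q_1(z) + \cdots + \lambda_k\nabla Q_k(z)
\end{equation}
for some $\lambda \in \cc^k$. Let $\Lambda(Q)$ be the set of points
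$(z, \xi)$ such that $(z, \xi, 0)$ lies in the Zariski closure of $U(Q)$. We
make no assumption on the common zero set of the $Q_i$.

\begin{thm}\label{2.7}
Every irreducible component $\Lambda$ of $\Lambda(Q)$ is Legendrian, and
\[
\delta(\Lambda) \leq \binom{n-1}{k-1}\, d^k(d-1)^{n-k}\,,
\]
where the right side is zero for $k > n$. In particular
$\delta(\Lambda) \leq \kappa(n,d)$.
\end{thm}
\pf
Let $X$ be the set of points $(z,t)$ at which all $Q_i(z)$ equal $t$ and the
gradients are independent. It is smooth of pure dimension $n + 2 - k$, and
$t$ is a submersion on it. The map $(z, \xi, t) \mapsto (z, t, [\lambda])$
identifies $U = U(Q)$ with the open subset of $X \times \pp^{k-1}$ on which
$\sum \lambda_i\,\partial Q_i/\partial y \neq 0$. So $U$ is smooth of pure
dimension $n + 1$, and $t$ is not constant on any component.

Let $W$ be an irreducible component of the closure of $U$ containing
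$\Lambda \times \{0\}$. Then $\Lambda \times \{0\}$ is a component of the
hypersurface $t = 0$ in $W$, and so $\dim \Lambda = n$. Let $K$ and $L$ be
the function fields of $\Lambda$ and $W$. By normalizing $W$ we find a
divisorial valuation $w$ of $L$ whose ring $V$ dominates the local ring of
$W$ along $\Lambda \times \{0\}$. Then $w(t) > 0$ and $K \subseteq k(w)$.

Put $\omega = \sum \xi_j\,dx_j - dy \in \Omega_V$. By (\ref{eq:mult}) we have
\[
\omega = \sum \lambda_i\,dQ_i = \Bigl(\sum \lambda_i\Bigr)\,dt
\hspace{2ex}\mbox{in $\Omega_L$}\,.
\]
Write $dt = \pi^{w(t)-1}\eta$ as in \ref{2.1}. Since $\eta$ is part of a basis
of $\Omega_V$, we have $\omega \in L\eta \cap \Omega_V = V\eta$. Hence
$\omega$ has image zero in $\Omega_{k(w)}$. In characteristic zero the map
$\Omega_K \rightarrow \Omega_{k(w)}$ is injective, so $\Lambda$ is Legendrian.

Let $\phi$ be an admissible sequence for $\Lambda$. The formulas defining
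the $\phi_i$ also define elements of $V$, which we denote by the same
letters. The residues of $\phi, y$ are algebraically independent, so $w$ is
trivial on the subfield $\cc(\phi, y)$ of $L$. Applying (D) over this
subfield to $t$, we get
\[
[K : \cc(\phi, y)] \leq [k(w) : \cc(\phi, y)] \leq [L : \cc(\phi, y, t)]\,.
\]
The last degree is the number of points in a general fiber of the map
$(\phi, y, t)$ on $W \cap U \cap \{\xi_l \neq 0\}$. This set is open in $U$,
because the components of the smooth variety $U$ are disjoint.

Suppose that $e$ of the $\phi_i$ are quotients $\xi_j/\xi_l$, so that
$e \leq n-1$. In terms of $(z, [\lambda]) \in \cc^{n+1} \times \pp^{k-1}$, the
fiber is described by the following $n + k$ equations.
\begin{itemize}
\item
The $k$ equations $Q_i(z) = \mbox{constant}$, of bidegree $(d, 0)$.
\item
The $n - e$ equations fixing $y$ and those $x_j$ that occur in $\phi$, of
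bidegree $(1, 0)$.
\item
For each quotient $\xi_j/\xi_l$ in $\phi$, with value $c_j$, the equation
\[
\sum_{i=1}^k \lambda_i \Bigl(\frac{\partial Q_i}{\partial x_j}
- c_j\,\frac{\partial Q_i}{\partial x_l}\Bigr) = 0\,,
\]
of bidegree $(d-1, 1)$.
\end{itemize}
The fiber is finite and is an open subset of the solution set of this
system. So its points are isolated solutions. By (B), their number is at
most the coefficient of $\alpha^{n+1}\beta^{k-1}$ in
$(d\alpha)^k\alpha^{n-e}((d-1)\alpha + \beta)^e$. This coefficient is
$\binom{e}{k-1}d^k(d-1)^{e-k+1}$, and it is zero if $e < k-1$. Since
$e \leq n - 1$, the assertion follows.

\section{Real case}
Let $d \geq 2$. A subset of a real affine space is {\it described in degree
$d$} if there is a finite set of polynomials of degree at most $d$ whose
signs at a point determine whether the point belongs to the subset. A
function $\Phi : \rr^n \rightarrow \rr \cup \{+\infty\}$ is {\it described in
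degree $d$} if its graph or its epigraph is so described as a subset of
$\rr^{n+1}$. Examples are the maximum of finitely many polynomials of degree
at most $d$, and such a polynomial restricted to a set described in degree
$d$ and extended by $+\infty$.

Suppose $\Phi(x)$ is finite. Following \cite[8.3]{rw}, a vector $\xi$ is a
{\it regular subgradient} of $\Phi$ at $x$ if
\[
\Phi(x') \geq \Phi(x) + \langle \xi, x' - x \rangle + o(|x' - x|)
\hspace{2ex}\mbox{as $x' \rightarrow x$}\,.
\]
The set $\partial\Phi(x)$ of {\it subgradients} consists of the limits of
regular subgradients at points $x_i$ with $x_i \rightarrow x$ and
$\Phi(x_i) \rightarrow \Phi(x)$.

\begin{lem}\label{3.1}
Let $Z \subseteq \rr^{n+1}$ be the common zero set of real polynomials
$P_1, \dots, P_r$ of degree at most $d$. Let $p \in Z$, and suppose that
$\nu = (\xi, -1) \in \rr^{n+1}$ satisfies
\[
\langle \nu, z - p \rangle \leq o(|z - p|)
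\hspace{2ex}\mbox{as $z \rightarrow p$ in $Z$}\,.
\]
Then $(p, \xi) \in \Lambda(Q)$ for some sequence $Q$ of distinct elements of
$\{\pm P_1, \dots, \pm P_r\}$.
\end{lem}
\pf
Let $\Sigma$ be the union of these finitely many sets $\Lambda(Q)$. It is
closed. Put $\tau = \max_i |P_i|$, with $\tau = 0$ if $r = 0$. For $s > 0$ let
$q = p + s\nu$, and for each positive integer $M$ let $z_M$ minimize
\[
|z - q|^2 + M\tau(z)^2
\]
on $\rr^{n+1}$. The minimum is at most $\dist(q, Z)^2$. Hence
$\tau(z_M) \rightarrow 0$, and a subsequence of the $z_M$ converges to a point
$z(s) \in Z$ nearest to $q$. From $|z(s) - q| \leq |p - q|$ we get
\[
|z(s) - p|^2 \leq 2s\,\langle \nu, z(s) - p \rangle\,.
\]
This shows first that $|z(s) - p| \leq 2s|\nu|$, and then, by the hypothesis,
that $|z(s) - p| = o(s)$ as $s \rightarrow 0$. Therefore
$(q - z(s))/s \rightarrow \nu$. So for small $s$ the vector $q - z(s)$ is a
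positive multiple of a vector $(\xi(s), -1)$, and $\xi(s) \rightarrow \xi$. It
suffices to prove that $(z(s), \xi(s)) \in \Sigma$.

Fix a small $s$. For large $M$ in the subsequence, $q - z_M$ is a positive
multiple of a vector $(\xi_M, -1)$, and $\xi_M \rightarrow \xi(s)$. Put
$t_M = \tau(z_M)$, and let $\mathcal{A}$ be the set of polynomials $\pm P_i$
taking the value $t_M$ at $z_M$. Let $w$ be a vector orthogonal to the
gradients at $z_M$ of all members of $\mathcal{A}$. Then
$\tau(z_M + \epsilon w) = t_M + O(\epsilon^2)$, and the minimality of $z_M$
forces $\langle q - z_M, w \rangle = 0$. Thus the nonzero vector
$(\xi_M, -1)$ lies in the span of these gradients.

Choose a sequence $Q$ in $\mathcal{A}$ whose gradients form a basis of the
span. Then $(z_M, \xi_M, t_M) \in U(Q)$. The same $Q$ occurs for infinitely
many $M$, and $t_M \rightarrow 0$. Hence $(z(s), \xi(s)) \in \Lambda(Q)$.

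\begin{lem}\label{3.2}
Let $\Phi$ be described in degree $d$. Then there are finitely many
Legendrian varieties $\Lambda$ with $\delta(\Lambda) \leq \kappa(n,d)$ whose
union contains all points $(x, \Phi(x), \xi)$ with
$\xi \in \partial\Phi(x)$.
\end{lem}
\pf
Let $\mathcal{P}$ be a finite set of polynomials of degree at most $d$ whose
signs describe the graph or the epigraph. We take the components of all
$\Lambda(Q)$, where $Q$ is a sequence of distinct elements of
$\mathcal{P} \cup -\mathcal{P}$. They have the required properties by
\ref{2.7}. Their union is closed, so it is enough to consider a regular
subgradient $\xi$ at $x$.

Put $p = (x, \Phi(x))$, and let $Z$ be the common zero set of those members
of $\mathcal{P}$ that vanish at $p$. Every member of $\mathcal{P}$ has
constant sign on $Z$ near $p$. Hence all points $z = (x', y')$ of $Z$ near
$p$ satisfy $y' \geq \Phi(x')$. For these points
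\[
\langle (\xi, -1), z - p \rangle \leq
\langle \xi, x' - x \rangle - \Phi(x') + \Phi(x) \leq o(|z - p|)\,,
\]
and \ref{3.1} applies.

\begin{thm}\label{3.3}
Let $\Phi : \rr^n \rightarrow \rr \cup \{+\infty\}$ be described in degree
$d$. For every compact set $E \subset \rr^n$ and every $y_0 \in \rr$, there
exist $\gamma, \epsilon > 0$ such that
\[
|\xi| \geq \gamma\,|\Phi(x) - y_0|^{1 - 1/\kappa(n,d)}
\]
whenever $x \in E$, $|\Phi(x) - y_0| \leq \epsilon$ and
$\xi \in \partial\Phi(x)$.
\end{thm}
\pf
Put $N = \kappa(n,d)$, which is at least $2$. If the assertion fails, there
are $x_i \in E$ and $\xi^{(i)} \in \partial\Phi(x_i)$ with
$\Phi(x_i) \rightarrow y_0$ and
\[
i\,|\xi^{(i)}| < |\Phi(x_i) - y_0|^{1-1/N}\,.
\]
Then $\xi^{(i)} \rightarrow 0$. After passing to a subsequence, the points
$(x_i, \Phi(x_i), \xi^{(i)})$ lie on one of the varieties of \ref{3.2} and
converge to a point of it. This contradicts \ref{2.5}\,(a).

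\vspace{1em}
The passage from a gradient inequality to a distance inequality is well
known (see \cite{bdlm}, \cite{ks}). We include a proof of the form we need.

\begin{lem}\label{3.4}
Let $\Phi : \rr^n \rightarrow \rr \cup \{+\infty\}$ be lower semicontinuous
with $S = \{\Phi \leq 0\}$ nonempty, and let $N \geq 1$ be a real number.
Suppose that for every compact set $E$ there are $\gamma, \epsilon > 0$ such
that $|\xi| \geq \gamma\,\Phi(x)^{1-1/N}$ for all regular subgradients $\xi$
at points $x \in E$ with $0 < \Phi(x) \leq \epsilon$. Then for every compact
set $E$ there is $\gamma > 0$ such that
$\Phi(x) \geq \gamma\,\dist(x, S)^N$ for all $x \in E \setminus S$.
\end{lem}
\pf
Put $\Psi = \max\{\Phi, 0\}^{1/N}$. If the conclusion fails, there is a
bounded sequence of points $x_i \not\in S$ such that the positive numbers
$\sigma_i = \Psi(x_i)$ and $\rho_i = \dist(x_i, S)$ satisfy
$\sigma_i/\rho_i \rightarrow 0$. The $\rho_i$ are bounded, so
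$\Phi(x_i) \rightarrow 0$.

The function $\Psi(x) + 4\sigma_i\rho_i^{-2}|x - x_i|^2$ is lower
semicontinuous and tends to infinity with $|x|$. Let $z_i$ be a point where
it is minimal. Comparing with $x_i$, we find $|z_i - x_i| \leq \rho_i/2$ and
$\Psi(z_i) \leq \sigma_i$. Hence the $z_i$ are bounded, they lie outside $S$,
and $\Phi(z_i) \rightarrow 0$. By minimality, $\Psi$ is bounded below by the
smooth function
\[
\psi_i(x) = \Psi(z_i) +
4\sigma_i\rho_i^{-2}\bigl(|z_i - x_i|^2 - |x - x_i|^2\bigr)\,,
\]
and $\psi_i(z_i) = \Psi(z_i) > 0$. So $\Phi \geq \psi_i^N$ near $z_i$, with
equality at $z_i$. The gradient of $\psi_i^N$ at $z_i$ is therefore a regular
subgradient of $\Phi$. Its norm is at most
$4N(\sigma_i/\rho_i)\,\Phi(z_i)^{1-1/N}$, which contradicts the hypothesis for
large $i$.

\begin{thm}\label{3.5}
Let $\Phi$ be lower semicontinuous and described in degree $d$, and assume
that $S = \{\Phi \leq 0\}$ is nonempty. For every compact set
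$E \subset \rr^n$ there exists $\gamma > 0$ such that
\[
\max\{\Phi(x), 0\} \geq \gamma\,\dist(x, S)^{\kappa(n,d)}
\hspace{2ex}\mbox{for all $x \in E$}\,.
\]
\end{thm}
\pf
By \ref{3.3} with $y_0 = 0$, the hypothesis of \ref{3.4} holds for
$N = \kappa(n,d)$.

\begin{rem}\label{3.6}
If $\Phi$ is described by $r$ polynomials, then the sequences $Q$ in
\ref{3.2} with $U(Q)$ nonempty have length $k \leq r$. So in \ref{3.3} and
\ref{3.5} the maximum defining $\kappa(n,d)$ may be restricted to
$k \leq r$. For the maximum of $r$ quadratic polynomials this gives
$\max_{k \leq r} \binom{n-1}{k-1}2^k$, which for fixed $r$ grows only
polynomially in $n$.
\end{rem}

The next two corollaries extend the theorems of Koll\'ar and Gwo\'zdziewicz
to arbitrary zero sets.

\begin{cor}\label{3.7}
Let $f_1, \dots, f_r, h_1, \dots, h_s$ be real polynomials of degree at most
$d$, and let $Y \subseteq \rr^n$ be the set where all $f_i \leq 0$ and all
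$h_j = 0$. Let $X$ be a closed set described in degree $d$ that meets $Y$,
for instance $X = \rr^n$ if $Y$ is nonempty. For every compact set
$E \subseteq X$ there is $\gamma > 0$ such that, for all $x \in E$, both
\[
\max_{i,j}\{0, f_i(x), |h_j(x)|\} \hspace{2ex}\mbox{and}\hspace{2ex}
\dist(x, Y)
\]
are at least $\gamma\,\dist(x, X \cap Y)^{\kappa(n,d)}$.
\end{cor}
\pf
Let $\Phi$ be the displayed maximum on $X$, and $+\infty$ elsewhere. It is
lower semicontinuous. Its epigraph is given by the conditions $x \in X$,
$y \geq 0$, $y \geq f_i(x)$ and $y \geq \pm h_j(x)$. So the first inequality
is \ref{3.5}. The second follows, because polynomials are Lipschitz on
bounded sets and hence $\Phi(x) = O(\dist(x, Y))$ on $E$.

\begin{cor}\label{3.8}
For every real polynomial $f$ of degree at most $d$ with $f(0) = 0$, both
inequalities in {\rm (\ref{eq:loj})} hold near the origin with
$N = (d-1)^n + 1$.
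\end{cor}
\pf
We may assume $f \neq 0$. The gradient inequality holds near every real zero
of $f$. This is clear at a noncritical point, and at a critical point it is
the restriction of \ref{2.6}\,(ii) to $\rr^n$. Where $f \neq 0$, the only
regular subgradient of $|f|$ is its gradient $\pm\nabla f$. By compactness,
$|f|$ satisfies the hypothesis of \ref{3.4}, and the second inequality
follows.

\begin{cor}\label{3.9}
Let $f$ and $g$ be continuous real functions on a compact set
$X \subset \rr^n$ whose graphs are described in degree $d$. If
$f^{-1}(0) \subseteq g^{-1}(0)$, then there is $\gamma > 0$ such that
$|f| \geq \gamma\,|g|^{\kappa(n+1,d)}$ on $X$.
\end{cor}
\pf
We may assume that $f$ has a zero. Let $E \subset \rr^{n+1}$ be the graph of
$g$, which is compact. Define $\Phi(x, u) = |f(x)|$ for $(x, u) \in E$, and
$\Phi = +\infty$ elsewhere. Then $\Phi$ is lower semicontinuous. Its graph
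consists of the points $(x, u, y)$ such that $(x, u) \in E$, $y \geq 0$, and
$(x, y)$ or $(x, -y)$ is on the graph of $f$. So $\Phi$ is described in
degree $d$. The set $S = \{\Phi \leq 0\}$ lies in the hyperplane $u = 0$.
Hence $\dist((x, g(x)), S) \geq |g(x)|$, and we apply \ref{3.5} in $n + 1$
variables.

\begin{cor}\label{3.10}
Let $f$ be a real analytic function on a connected open set
$D \subseteq \rr^n$, and suppose $Q(x, f(x)) = 0$ on $D$ for a nonzero
polynomial $Q$ of degree at most $d$. Then near every point $p \in D$ we have
$|\nabla f| \geq \gamma\,|f - f(p)|^{1-1/N}$ for some $\gamma > 0$, with
$N = d(d-1)^{n-1}$.
\end{cor}
\pf
Since $D$ is connected, we may replace $Q$ by a factor that is irreducible
over $\cc$. The graph of $f$ projects onto a Zariski dense subset of $\cc^n$.
So it is Zariski dense in the hypersurface $Q = 0$, and $Q$ involves $y$.
Hence $\partial Q/\partial y$ does not vanish identically on the graph. On a
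dense subset of $D$ it is nonzero, and there $(\nabla f, -1)$ is a multiple
of $\nabla Q$. By continuity, $(x, f(x), \nabla f(x)) \in \Lambda(Q)$ for all
$x \in D$. The assertion now follows from \ref{2.7} with $k = 1$ and
\ref{2.5}\,(a).

\section{Examples}
Our first example uses (\ref{eq:length}) to show that the bound
\ref{2.6}\,(i) can be attained at a nonisolated critical point. The others
give the lower bounds. They are versions of the chains of equations familiar
from \cite{g}, \cite{k} and \cite{bm}.

\begin{ex}\label{4.1}
Let $f = x_1^{e_1} \cdots x_n^{e_n}$, where all $e_i \geq 1$ and
$e = e_1 + \cdots + e_n \geq 2$. At the origin the number in
\ref{2.6}\,{\rm (i)} is $e$, and no smaller $N$ is possible.
\end{ex}
\pf
Here $I = (f/x_1, \dots, f/x_n)$. Let $R$ be the local ring at the origin,
and let $a_1, \dots, a_{n-1}$ be general linear combinations of these
generators. Outside the zero set of $I$, the equations $a_i = 0$ say that
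$(f/x_1, \dots, f/x_n)$ is a nonzero multiple of a fixed vector with nonzero
entries. They therefore define a reduced line through the origin, with the
origin removed. So $R/((a_1, \dots, a_{n-1}) : I^\infty)$ is the local ring of
this line. On it a general element of $I$ vanishes to order $e - 1$, and
(\ref{eq:length}) gives $\jm{IR} = e - 1$.

The centers of the Rees valuations of $I$ are stable under the torus, so they
have the form $\gp = (x_i \mid i \in T)$. The ideal $I_\gp$ is generated by
the partial derivatives of $\prod_{i \in T} x_i^{e_i}$, and the same
computation gives $\jm{I_\gp} = \sum_{i \in T} e_i - 1 \leq e - 1$. Thus
\ref{2.6}\,(i) holds with some $N \leq e$. On the other hand, at the points
$(s, \dots, s)$ we have $|f| = |s|^e$ and $|\nabla f| = O(|s|^{e-1})$. So
$N \geq e$ is necessary.

\begin{ex}\label{4.2}
In \ref{3.3}, \ref{3.5} and \ref{3.7}, the number $\kappa(n,d)$ cannot be
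replaced by any number smaller than $d^n$. In particular these results are
optimal for $n \leq 2$ and for $(n, d) = (3, 2)$.
\end{ex}
\pf
Let
\[
\Phi = \max\{\,|x_1^d|,\ |x_1 - x_2^d|,\ \dots,\ |x_{n-1} - x_n^d|\,\}\,.
\]
Its only zero is the origin. On the curve $x_i = s^{d^{n-i}}$ we have
$\Phi = |s|^{d^n}$ and $|x| \geq |s|$. This proves the assertion for \ref{3.5}
and \ref{3.7}, and by \ref{3.4} it also proves it for \ref{3.3}. Finally,
$\kappa(1,d) = d$, $\kappa(2,d) = d^2$ and $\kappa(3,2) = 8$.

\begin{ex}\label{4.3}
In \ref{3.8} and \ref{3.10} one must have
$N \geq 2\lfloor d/2 \rfloor^n$ in general. So for fixed $n$ these bounds
also have the correct order in $d$.
\end{ex}
\pf
Put $e = \lfloor d/2 \rfloor$ and
\[
f = x_1^{2e} + (x_1 - x_2^e)^2 + \cdots + (x_{n-1} - x_n^e)^2\,.
\]
The origin is the only real zero of $f$, and $f = s^{2e^n}$ on the curve
$x_i = s^{e^{n-i}}$. Hence the distance inequality requires $N \geq 2e^n$. By
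\ref{3.4}, so does the gradient inequality.

\begin{ex}\label{4.4}
In \ref{3.9} the exponent cannot be smaller than $d^{n+1}$ in general. So for
fixed $n$ its order in $d$ is exactly $d^{n+1}$.
\end{ex}
\pf
Let $X$ be the set where $0 \leq x_n \leq 1$ and $x_i = x_{i+1}^d$ for
$1 \leq i < n$. Let $f = x_1^d$ and $g = x_n^{1/d}$ on $X$. Over $X$ the two
graphs are given by $y = x_1^d$, and by $y^d = x_n$ with $y \geq 0$. So both
are described in degree $d$, and $f = g^{d^{n+1}}$.

\end{document}
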